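\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}{Question}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}

\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hq}{\mathbb H}
\newcommand{\Pj}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Herm}{Herm}
\numberwithin{equation}{section}

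\begin{document}

\title[Holomorphic actions of quaternionic lattices]{On the holomorphic actions of quaternionic hyperbolic lattices on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the K\"ahler form of Zimmer's conjecture for the lattices of the rank one group $\Sp(m,1)$, $m\geq 2$. If such a lattice acts holomorphically, with infinite image, on a compact K\"ahler manifold $X$, then $\dim X\geq 2m+1$, with equality only for the projective space. If the action on cohomology has infinite image, then $\dim X\geq 2m+2$; this value is attained on a complex torus. No invariant measure is assumed.
\end{abstract}

\maketitle

\texttt{AMS classification numbers: 32M05, 22E40, 32Q15, 32U40.}

\medskip

The group $\Sp(m,1)$, which acts by isometries on the quaternionic hyperbolic space, is a real form of $\Sp_{2m+2}(\C)$. All of its lattices therefore act on $\Pj^{2m+1}(\C)$, and some of them act on complex tori of dimension $2m+2$. For $m\geq 2$ the linear representations of these lattices are superrigid, as in higher rank, and Zimmer's program (see \cite{Fis11}) leads one to expect that non-linear actions cannot exist in smaller dimension.

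\begin{que}
\label{main question}
Let $\Gamma$ be a lattice in $\Sp(m,1)$, $m\geq 2$. What is the smallest dimension of a compact K\"ahler manifold on which $\Gamma$ acts holomorphically with infinite image?
\end{que}

The known bounds for holomorphic actions of lattices, due to Cantat and to Cantat and Zeghib, are expressed in terms of the real rank, which here equals $1$. Curves and surfaces can be excluded by means of property (T), but to our knowledge no lower bound growing with $m$ was available, except for actions preserving a measure (see Section \ref{sec:known}). Our first result answers Question \ref{main question} for every lattice.

\begin{THM}
\label{thm:zimmer}
Let $\Gamma$ be a lattice in $\Sp(m,1)$, $m\geq2$, let $X$ be a connected compact K\"ahler manifold and let $\Gamma\to\Aut(X)$ be a homomorphism with infinite image. Then $\dim_\C X\geq 2m+1$. If equality holds, then $X$ is isomorphic to $\Pj^{2m+1}(\C)$.
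\end{THM}

This is deduced in \S\ref{sec:proof A} from a statement on cohomology, which is the core of the paper.

\begin{THM}
\label{thm:cohomology}
In the same situation, suppose that the image of $\Gamma$ in $\GL(H^*(X,\R))$ is infinite. Then $\dim_\C X\geq 2m+2$.
\end{THM}

To such an action we attach positive closed currents, indexed by the boundary of the hyperbolic space. Theorem \ref{thm:cohomology} follows from Proposition \ref{prop:linear} (when these currents depend linearly on their cohomology classes) and from Propositions \ref{prop:nonlinear} and \ref{prop:quintic} (when they do not).

\begin{rem}
The lattice need not be cocompact, and $X$ need not be projective. The bound of Theorem \ref{thm:zimmer} is attained for every lattice, and that of Theorem \ref{thm:cohomology} for every $m$.
\end{rem}

Section \ref{sec:tools} collects what we need about $\Sp(m,1)$, its lattices and the Hodge index theorem, and Section \ref{sec:known} reviews the known cases. The currents are constructed in Section \ref{sec:green}. Sections \ref{sec:linear} and \ref{sec:nonlinear} treat the linear and the non-linear case. In Section \ref{sec:proofs} we prove the two theorems, give the examples, and indicate what remains open for the group $F_4^{-20}$.

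\section{Setting and main tools}
\label{sec:tools}

In the whole paper $G=\Sp(m,1)$ with $m\geq 2$, and $\Gamma\subset G$ is a lattice acting holomorphically on a connected compact K\"ahler manifold $X$ of complex dimension $d$. We denote by $\omega$ a K\"ahler form, by $\kappa$ its class, and we set $dd^c=\frac i\pi\partial\bar\partial$. The symbol $\lesssim$ denotes an inequality up to a multiplicative constant.

\subsection{The group and its spherical representations}

Let $G=KAN$ be an Iwasawa decomposition, with $A=\{a_t=\exp(tH)\}$. We normalize $H$ so that its eigenvalues on $\mf n$ are $1$ and $2$; their multiplicities are $4m-4$ and $3$. Let $\bar N$ be the opposite unipotent group and let $M\cong\Sp(1)\times\Sp(m-1)$ be the centralizer of $A$ in $K$. The base point of $G/K$ is denoted by $o$, and the metric is scaled so that $\dist(o,a_to)=|t|$.

In suitable coordinates on a Cartan subalgebra of $\mf g_\C$ we have $H=(1,1,0,\ldots,0)$, and the simple roots are $\beta_i=e_i-e_{i+1}$ for $i\leq m$ and $\beta_{m+1}=2e_{m+1}$. The $\beta_i$ with $i\neq2$ are the simple roots of $\mf m_\C$, while $\beta_2(H)=1$.

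Suppose that a non-zero vector $v$ of a finite dimensional real representation is fixed by $MN$ and satisfies $a_tv=e^{\lambda t}v$. Then $v$ is a highest weight vector of weight $k(e_1+e_2)$, where $k=\lambda/2$ is a non-negative integer, and it generates an absolutely irreducible representation $V_k$. By a \emph{matrix coefficient} we shall mean a function $g\mapsto\ell(gv)$ with $\ell\in V_k^*$.

Let $Y\in\bar{\mf n}_\C$ be a root vector for $-\beta_2$, and let $\mc D_k$ be the complex span of $\Ad(M)Y^{k+1}$ in the enveloping algebra $U(\bar{\mf n}_\C)$. We write $R$ for the action of $G$ and of $U(\mf g_\C)$ on distributions on $G$ by right translation. The next lemma describes the first Bernstein--Gelfand--Gelfand operator.

\begin{lemma}
\label{bgg}
Let $f\in L^1_{loc}(G)$ be a real function such that $f(gba_tn)=e^{2kt}f(g)$ for $b\in M$, $t\in\R$ and $n\in N$.
\begin{enumerate}
\item For $D\in\mc D_k$ we have $R(ba_tn)R(D)f=e^{(k-1)t}R(\Ad(b)D)f$.
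\item $R(D)f=0$ for all $D\in\mc D_k$ if and only if $f$ is almost everywhere equal to a matrix coefficient.
\end{enumerate}
\end{lemma}

\begin{proof}
For the action $R$, $f$ is a highest weight vector of weight $k(e_1+e_2)$, killed by $\mf m$. The $\mf{sl}_2$-relations show that $R(Y^{k+1})f$ is killed by all positive root vectors; since $\Ad(a_t)Y=e^{-t}Y$, this gives (1).

The annihilator of $v$ in $U(\mf g_\C)$ is generated by the highest weight relations, by $\mf m_\C$ and by $Y^{k+1}$ \cite[\S21.4]{Hum72}. In particular $\mc D_k$ kills matrix coefficients. Conversely, if $f$ is smooth and killed by $\mc D_k$, then $\ell_g(Dv):=R(D)f(g)$, for $D\in U(\mf g_\C)$, defines a linear form $\ell_g$ on $V_k\otimes\C$. The derivative of $g\mapsto\ell_g\circ g^{-1}$ vanishes, so $f(g)=\ell_e(gv)$. The general case follows by convolving on the left, because the space of matrix coefficients has finite dimension.
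\end{proof}

\begin{lemma}
\label{M-orbits}
The $M$-orbit of a non-zero element of $\mc D_1^*$ has real dimension at least $2m-1$.
\end{lemma}

\begin{proof}
The element $Y^2$ is a highest weight vector for $\mf m_\C$, and its weight $-2\beta_2$ is orthogonal neither to $\beta_1$ nor to $\beta_3$. Hence $\mc D_1^*$ is irreducible, and neither simple factor of $M$ fixes a non-zero vector. Thus $M$ acts on the orbit isometrically and with finite kernel. If $e$ is the dimension of the orbit, we get
$$e(e+1)/2\geq\dim M=3+(m-1)(2m-1),$$
so that $e>2m-2$.
\end{proof}

\subsection{Cusps}

Fix a measurable map $g\mapsto\gamma(g)\in\Gamma$ such that $\gamma(g)o$ is a point of $\Gamma o$ closest to $go$, with $\gamma(e)=e$ and $\gamma(\gamma'g)=\gamma'\gamma(g)$ for $\gamma'\in\Gamma$. Set
$$\tau(g)=\exp\dist(go,\Gamma o).$$

\begin{lemma}
\label{cusps}
\begin{enumerate}
\item $\tau\in L^p(\Gamma\backslash G)$ for all $p<4m+2$.
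\item For every $C_0$ there exists $C$ with the following property. If $\dist(go,g'o)\leq C_0$, there is a chain $\gamma(g)=\gamma_0,\gamma_1,\ldots,\gamma_l=\gamma(g')$ in $\Gamma$ such that
$$l\leq C\tau(g),\qquad\dist(\gamma_io,\gamma_{i+1}o)\leq C,\qquad\dist(\gamma_io,go)\leq\log\tau(g)+C.$$
\item If $\Gamma$ is not cocompact, it contains a unipotent element $\gamma$ such that $\dist(o,\gamma^jo)=2\log j+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{GR70}, $\Gamma$ acts cocompactly on the complement of an invariant family of disjoint horoballs, finite in number modulo $\Gamma$, which we may take disjoint from $\Gamma o$. Moreover $\Gamma$ meets the conjugate of $N$ attached to each horoball in a cocompact lattice. Up to an isometry such a horoball is $\{na_so:\ n\in N,\ s>0\}$. There the volume element is $e^{-(4m+2)s}dn\,ds$ and $\log\tau=s+O(1)$, which proves (1).

Let $|n|$ be the Carnot distance from $e$ to $n$ in $N$. We use the standard estimate
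\begin{equation}
\label{distance}
\dist(no,a_so)=s+2\log^+(e^{-s}|n|)+O(1),\qquad s\geq0.
\end{equation}
A non-central element $n$ of $N$ satisfies $|n^j|\asymp j$, whence (3).

Assertion (2) is clear when $\tau(g)$ is bounded, so we may assume that $go$ is the point $a_so$ of a horoball as above, with $s$ large. The points $\gamma(g)o$ and $\gamma(g')o$ lie outside the horoball, at distance $s+O(1)$ from $a_so$. By \eqref{distance} they are at bounded distance from points $no$ and $n'o$ with $|n|,|n'|\lesssim e^s$. Join $n$ to $n'$ by a horizontal path of length $\lesssim e^s$, and replace its points at integer times by nearby points of the $\Gamma$-orbit. The last inequality in (2) follows again from \eqref{distance}.
\end{proof}

\subsection{Superrigidity and first constraints}
\label{sec:superrigidity}

The group $\Gamma$ has property (T); hence it is finitely generated and its finite index subgroups have finite abelianization. For this, for the Borel density theorem, and for the theorems of Moore and Howe--Moore we refer to \cite{WM15}.

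\begin{thm}[Corlette, Gromov--Schoen \cite{Cor92,GS92}; see {\cite[Chapter 16]{WM15}}]
\label{superrigidity}
\leavevmode
\begin{enumerate}
\item Let $\rho$ be a finite dimensional real representation of $\Gamma$. On a finite index subgroup one has $\rho(\gamma)=\pi(\gamma)c(\gamma)$, where $\pi$ is a continuous representation of $G$ and $c$ is a homomorphism to a compact group commuting with $\pi(G)$.
\item Let $\mathbf S$ be an absolutely simple adjoint group over a local field $\mathbf k$ of characteristic zero. If some homomorphism $\Gamma\to\mathbf S(\mathbf k)$ has Zariski dense and unbounded image, then $\mathbf S$ has type $C_{m+1}$.
\end{enumerate}
\end{thm}

We apply (1) to the action $\rho(\gamma)=\gamma_*$ on $W:=H^{1,1}(X,\R)$. We replace $\Gamma$ by the finite index subgroup, and denote by $L$ the closure of $c(\Gamma)$. Choose a Euclidean norm on $W$ which is invariant under $\pi(K)$ and $L$ and for which $\pi(a_t)$ is self-adjoint. If $\lambda$ is the largest eigenvalue of $H$ on $W$, then
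\begin{equation}
\label{norm pi}
\norm{\pi(g)}=e^{\lambda\dist(o,go)}.
\end{equation}

To control the cusps we need the following consequence of the Hodge index theorem. It was proved by Lo Bianco for threefolds \cite{LB19}, and by Dinh, Lin, Oguiso and Zhang in general.

\begin{thm}[{\cite[Theorem 1.1]{DLOZ22}}]
\label{jordan}
If an automorphism $f$ of $X$ has spectral radius $1$ on $W$, then the norm of $(f^j)^*$ on $W$ is $O(j^{2d-2})$.
\end{thm}

\begin{lemma}
\label{integrability}
If the image of $\Gamma$ in $\GL(H^*(X,\R))$ is infinite, then $\lambda>0$. If $d\leq 4m+1$, then $\tau^{\lambda+1}\in L^1(\Gamma\backslash G)$.
\end{lemma}

\begin{proof}
If $\lambda=0$, then $\rho(\Gamma)$ is bounded and fixes a K\"ahler class. By the theorem of Fujiki and Lieberman \cite{Fuj78,Lie78}, a finite index subgroup of $\Gamma$ then maps to $\Aut(X)^0$, which acts trivially on cohomology.

The second assertion is trivial if $\Gamma$ is cocompact. Otherwise, for $\gamma$ as in Lemma \ref{cusps}.(3), we have $\norm{\rho(\gamma)^{\pm j}}\asymp j^{2\lambda}$ by \eqref{norm pi}. Theorem \ref{jordan} gives $\lambda+1\leq d<4m+2$, and Lemma \ref{cusps}.(1) applies.
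\end{proof}

\subsection{The Hodge index theorem and an invariant polynomial}

\begin{thm}[Mixed Hodge index theorem, see \cite{DN06}]
\label{hodge}
If $\alpha_1,\ldots,\alpha_{d-2}$ are nef classes, the quadratic form $w\mapsto w^2\alpha_1\cdots\alpha_{d-2}$ on $W$ has at most one positive eigenvalue.
\end{thm}

Let $V\neq0$ be a $\pi(G)$-invariant subspace of $W$, spanned by nef classes, on which $L$ acts trivially.

\begin{dfn}
\label{def:nu}
The numerical dimension of $V$ is the largest integer $\nu\leq d$ such that the polynomial $P(w)=w^\nu\kappa^{d-\nu}$ does not vanish identically on $V$.
\end{dfn}

Although $\kappa$ is not invariant, $P$ is. The argument is of a type introduced by Dinh and Sibony \cite{DS04}.

\begin{lemma}
\label{invariant polynomial}
The polynomial $P$ on $V$ is $G$-invariant.
\end{lemma}

\begin{proof}
For a tuple $\alpha=(\alpha_1,\ldots,\alpha_{d-\nu})$ of K\"ahler classes, set $P_\alpha(w)=w^\nu\alpha_1\cdots\alpha_{d-\nu}$. We claim that these polynomials on $V$ are all proportional. We may assume that $\nu<d$, and it suffices to compare $\alpha$ with a tuple $\alpha'=(\alpha_1',\alpha_2,\ldots,\alpha_{d-\nu})$.

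Let $w$ be an interior point of the cone of nef classes of $V$, and set
$$Q(x,y)=x\,y\,w^{\nu-1}\alpha_2\cdots\alpha_{d-\nu},\qquad x,y\in W.$$
Intersection numbers of nef classes are monotone. A multiple of $w$ dominates any nef class of $V$, and any two K\"ahler classes are comparable. The definition of $\nu$ thus implies that $Q$ vanishes on $V\times V$, and that $Q(w,\alpha_1)$ and $Q(w,\alpha_1')$ are positive.

Since $w$ is isotropic and is not in the kernel of $Q$, Theorem \ref{hodge} shows that $Q$ is negative semi-definite on $w^\perp$. Every $u\in V$ is an isotropic vector of $w^\perp$, hence is orthogonal to $w^\perp$, and in particular to $Q(w,\alpha_1')\alpha_1-Q(w,\alpha_1)\alpha_1'$. Therefore
$$\frac{Q(u,\alpha_1)}{Q(w,\alpha_1)}=\frac{Q(u,\alpha_1')}{Q(w,\alpha_1')}.$$
This says that $\log P_\alpha$ and $\log P_{\alpha'}$ have the same differential at $w$, and proves the claim.

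Since $P(\pi(\gamma)w)=w^\nu(\gamma^*\kappa)^{d-\nu}$, the line $\R P$ is $\Gamma$-invariant. It is $G$-invariant by Borel density, and $G$ has no non-trivial character.
\end{proof}

\section{The known cases}
\label{sec:known}

\subsection{Higher rank}

Cantat \cite{Can04} proved that if a lattice in a simple Lie group of real rank $r\geq2$ acts on a compact K\"ahler manifold with infinite image, then the dimension is at least $r$. Cantat and Zeghib \cite{CZ12} classified the actions in dimensions $r$ and $r+1$. These proofs apply the Hodge index theorem to the weights of a split torus, so that they detect only the real rank. The $p$-adic method of Cantat and Xie \cite{CX18} covers birational actions, but relies on the congruence subgroup property, which is not known for lattices of $\Sp(m,1)$. The work of Brown, Fisher and Hurtado on smooth actions \cite{BFH22} also requires rank at least $2$.

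\subsection{Rank one}

An infinite group with property (T) of automorphisms of a compact K\"ahler surface is birationally conjugate to a subgroup of $\mathrm{PGL}_3(\C)$ \cite{Can11}. With superrigidity this gives the lower bound $3$ in Question \ref{main question}.

For actions preserving a probability measure one can use the cocycle superrigidity theorem of Corlette and Zimmer \cite{CoZ94}. The recent preprint \cite[Theorem 1.7]{PT26} obtains the finiteness of smooth volume-preserving actions of lattices of $\Sp(m,1)$ in real dimension less than $4m$. Such results do not apply to Question \ref{main question}: already the standard action on $\Pj^{2m+1}(\C)$ preserves no probability measure.

\section{Actions of quaternionic lattices: Green currents}
\label{sec:green}

In this section and the next two we assume that \emph{the action on cohomology has infinite image and that $d\leq4m+1$}. By Lemma \ref{integrability}, $\lambda>0$ and $\tau^{\lambda+1}$ is integrable. The plan is as follows.
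\begin{enumerate}
\item We construct positive currents $T(g)$ whose classes form the orbit of a highest weight vector of a subrepresentation $V\cong V_k$ of $W$.
\item If $T(g)$ depends linearly on its class, then $P$ is a sum of determinants of Hermitian matrices of size $\nu$. This produces a non-trivial representation of $\mf g$ on $\C^\nu$.
\item Otherwise $k=1$, and the potentials of the $T(g)$ map $X$ onto a set containing a manifold of dimension $6m-2$. A count of Monge--Amp\`ere masses then shows that $\nu$ is large.
\end{enumerate}

\subsection{Construction of the currents}

We use the telescoping method of \cite{Can01,DS05}. On surfaces, equivariant families of such currents were built in \cite{CD23,FT23}; for the fact that a highest weight orbit consists of nef classes, compare \cite{CZ12}.

Let $\mc Z$ be the space of closed real $(1,1)$-currents with continuous local potentials. For an exact element $dd^c\varphi$ of $\mc Z$ we set $\norm{dd^c\varphi}=\max\varphi-\min\varphi$; this norm is complete and $\Gamma$-invariant. Choose a linear map $\sigma$ sending each $w\in W$ to a smooth closed form in the class $w$, and put
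$$\sigma_g(w)=\gamma(g)_*\,\sigma\big(\rho(\gamma(g))^{-1}w\big),\qquad g\in G.$$
This is again a smooth form in the class $w$.

Along a chain as in Lemma \ref{cusps}.(2), the elements $\gamma_i^{-1}\gamma_{i+1}$ belong to a finite set, so
$$\norm{\sigma_{\gamma_i}(w)-\sigma_{\gamma_{i+1}}(w)}\lesssim\norm{\rho(\gamma_i)^{-1}w}\lesssim\tau(g)^\lambda\norm{\pi(g)^{-1}w}$$
by \eqref{norm pi}. Summing over the chain, we obtain
\begin{equation}
\label{basic estimate}
\norm{\sigma_g(w)-\sigma_{g'}(w)}\lesssim\tau(g)^{\lambda+1}\norm{\pi(g)^{-1}w}\qquad\text{if }\dist(go,g'o)\leq C_0,
\end{equation}
with a constant depending on $C_0$.

\begin{prop}
\label{green}
There exist a non-zero class $v\in W$, fixed by $MN$ and by $L$ and satisfying $\pi(a_t)v=e^{\lambda t}v$, and a measurable map $T\colon G\to\mc Z$, defined almost everywhere, such that:
\begin{enumerate}
\item $T(g)$ is a positive current in the class $\pi(g)v$, and this class is nef;
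\item $T(\gamma g)=\gamma_*T(g)$ and $T(gba_tn)=e^{\lambda t}T(g)$ for $\gamma\in\Gamma$, $b\in M$, $n\in N$;
\item the $\Gamma$-invariant function $E(g)=\norm{T(g)-\sigma_g(\pi(g)v)}$ belongs to $L^p(\Gamma\backslash G)$, $p\geq1$, whenever $\tau^{\lambda+1}$ does.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W_\mu$ be the eigenspaces of $H$. The space $W_\lambda$ is stable under $M$ and $L$, and is fixed pointwise by $N$. By the Borel--Cantelli lemma, almost every $g$ satisfies $\tau(ga_t)=e^{o(t)}$ as $t\to+\infty$. This condition is invariant under $\Gamma$ on the left. It is also invariant under $MAN$ on the right, because $a_{-t}ya_t$ stays bounded for $y\in MAN$.

For such a $g$ and for $w\in W_\lambda$, \eqref{basic estimate} shows that the limit
$$T(g,w)=\lim_{t\to+\infty}\sigma_{ga_t}(\pi(g)w)$$
exists, that $T(gy,w)=T(g,\pi(y)w)$ for $y\in MAN$, and that
\begin{equation}
\label{series}
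\norm{T(g,w)-\sigma_g(\pi(g)w)}\lesssim\norm w\sum_{j\geq0}e^{-\lambda j}\tau(ga_j)^{\lambda+1}.
\end{equation}
By construction $\gamma_*T(g,w)=T(\gamma g,c(\gamma)w)$.

The K\"ahler cone is open, so we may choose $\omega$ such that the component $\kappa_\lambda$ of $\kappa$ in $W_\lambda$ is not zero. We claim that, for almost every $g$, the current $T(g,\pi(b)l\kappa_\lambda)$ is a limit of K\"ahler forms for all $(b,l)\in M\times L$.

Embed $\Gamma$ as a lattice in $G\times L$ by $\gamma\mapsto(\gamma,c(\gamma))$. Since $c(\Gamma)$ is dense in $L$, the group $G$ acts ergodically on the quotient, and so does $A$ by Moore's theorem. Hence, for almost every $g$, the forward orbit of $(g,e)$ is dense. Given $(b,l)$, we can then find $t_j\to+\infty$ and $\gamma_j\in\Gamma$ such that $\gamma_j^{-1}ga_{t_j}\to b^{-1}$ and $c(\gamma_j)\to l$. Thus
$$\rho(\gamma_j)\kappa=\pi(ga_{t_j})\kappa_j,\qquad\text{where }\kappa_j\to\pi(b)l\kappa.$$
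The elements $\gamma_j^{-1}\gamma(ga_{t_j})$ lie in a finite set. So, up to an exact form whose norm tends to $0$, the K\"ahler form $e^{-\lambda t_j}(\gamma_j)_*\omega$ equals
$$\sum_\mu e^{(\mu-\lambda)t_j}\sigma_{ga_{t_j}}(\pi(g)\kappa_{j,\mu}),$$
where $\kappa_{j,\mu}$ is the component of $\kappa_j$ in $W_\mu$. The term $\mu=\lambda$ tends to $T(g,\pi(b)l\kappa_\lambda)$. The other terms tend to $0$, because \eqref{basic estimate} gives
$$\norm{(\sigma_{ga_{t_j}}-\sigma_g)(\pi(g)\kappa_{j,\mu})}\leq e^{(\max(\mu,0)+o(1))t_j}.$$
This proves the claim.

Let $v$ be the average of $\pi(b)l\kappa_\lambda$ over $M\times L$, and set $T(g)=T(g,v)$. For almost every $g$ the class $\pi(g)v$ is an average of non-zero nef classes, so $v\neq0$ and (1) holds. We have already checked (2), and (3) follows from \eqref{series}.
\end{proof}

\subsection{Linear and non-linear families}

From now on $V\cong V_k$ is the span of $\pi(G)v$, so that $\lambda=2k\geq2$, and $\nu$ and $P$ are as in Definition \ref{def:nu}. Fix $x_0\in X$ and write
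$$T(g)=\sigma(\pi(g)v)+dd^cu(g),\qquad u(g)\in C^0(X),\quad u(g)(x_0)=0.$$
On compact subsets of $G$ we have $\norm{u(g)}_\infty\leq E(g)+O(1)$, so $u$ is locally integrable with values in $C^0(X)$. For $\chi\in C_c^\infty(G)$ we denote by $T(\chi)$, $u(\chi)$ and $\pi(\chi)$ the integrals of $T$, $u$ and $\pi$ against $\chi(g)\,dg$. The current $T(\chi)\in\mc Z$ has class $\pi(\chi)v$, and it is positive if $\chi\geq0$.

\begin{dfn}
The family $T$ is \emph{linear} if $T(\chi)=0$ whenever $\pi(\chi)v=0$.
\end{dfn}

\section{Actions of quaternionic lattices: the linear case}
\label{sec:linear}

In this section $T$ is assumed to be linear. Then $s(\pi(\chi)v):=T(\chi)$ defines a linear map $s\colon V\to\mc Z$, and $s(w)$ has class $w$. Let $\mc C\subset V$ be the closed convex cone generated by $\pi(G)v$, and let $v_0$ be an interior point of $\mc C$. By continuity $s(w)\geq0$ for all $w\in\mc C$.

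We shall use twice that a vector with bounded orbit in a finite dimensional representation of $G$ is fixed; indeed $G$ has no non-trivial continuous homomorphism to a compact Lie group.

\subsection{Determinantal polynomials}

Let $\Herm_\nu$ be the space of complex Hermitian matrices of size $\nu$. Call a linear map $q\colon V\to\Herm_\nu$ \emph{positive} if $q(w)\geq0$ for all $w\in\mc C$, and let $\mc Q$ be the set of positive maps with $q(v_0)=I$. The set $\mc Q$ is compact, since $v_0\pm\varepsilon w\in\mc C$ for small $\varepsilon$.

\begin{lemma}
\label{determinant}
There exists $q\in\mc Q$ such that the polynomial $\det q(w)$ is $G$-invariant.
\end{lemma}

\begin{proof}
The polynomials $\det q$, $q\in\mc Q$, form a compact set and take the value $1$ at $v_0$. The convex cone $\mc K$ which they generate is therefore closed. It contains $\det q$ for every positive $q$: if $q(v_0)$ is invertible we can normalize it to be $I$, and otherwise its kernel is contained in that of every $q(w)$, so $\det q=0$.

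Let us show that $P\in\mc K$. Take a finite partition of unity $(\theta_i)$ subordinate to coordinate balls. On the $i$-th ball write $s(w)=dd^c\varphi_{i,w}$, with $\varphi_{i,w}$ continuous and linear in $w$, and let $\varphi_{i,w}^\varepsilon$ be its regularization by convolution. For $w\in\mc C$ these functions are plurisubharmonic and converge locally uniformly, so by \cite{BT76}
$$P(w)=\int_Xs(w)^\nu\wedge\omega^{d-\nu}=\lim_{\varepsilon\to0}\sum_i\int\theta_i\,(dd^c\varphi_{i,w}^\varepsilon)^\nu\wedge\omega^{d-\nu}.$$
At each point, the density of $(dd^c\varphi_{i,w}^\varepsilon)^\nu\wedge\omega^{d-\nu}$ is a positive multiple of the sum of the principal $\nu\times\nu$ minors of $dd^c\varphi_{i,w}^\varepsilon$ in an $\omega$-orthonormal frame. As a function of $w$, each minor is the determinant of a positive map. Hence $P\in\mc K$.

It follows that $P$ is a finite sum $\sum c_j\det q_j$ with $c_j>0$ and $q_j\in\mc Q$. By Lemma \ref{invariant polynomial},
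$$0\leq c_1\det q_1(\pi(g)w)\leq P(w)\qquad\text{for all }g\in G,\ w\in\mc C.$$
Thus the $G$-orbit of $\det q_1$ is bounded, and $\det q_1$ is invariant.
\end{proof}

\subsection{From determinants to representations}

\begin{prop}
\label{prop:linear}
If $T$ is linear, then $\nu\geq2m+2$.
\end{prop}

\begin{proof}
Let $q$ be given by Lemma \ref{determinant}. For $g\in G$ the matrix $B_g=q(\pi(g)v_0)^{1/2}$ has determinant $1$, and $q\circ\pi(g)=B_g\,q_g\,B_g$ for some $q_g\in\mc Q$. For $j\geq1$ consider the multilinear form on $V^{2j}$
$$I_j(q)(w_1',w_1,\ldots,w_j',w_j)=\tr\big(\adj q(w_1')\,q(w_1)\cdots\adj q(w_j')\,q(w_j)\big),$$
where $\adj$ denotes the adjugate matrix. It does not change when $q$ is replaced by $BqB^*$ with $|\det B|=1$. Hence the translate of $I_j(q)$ by $g$ equals $I_j(q_g)$. Since $\mc Q$ is compact, $I_j(q)$ has bounded orbit, and therefore $I_j(q_g)=I_j(q)$. Taking all the $w_i'$ equal to $v_0$, we find
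$$\tr\big(q_g(w_1)\cdots q_g(w_j)\big)=\tr\big(q(w_1)\cdots q(w_j)\big)\qquad\text{for all }j\text{ and all }w_i\in V.$$
So $q$ and $q_g$ define $*$-representations of the tensor algebra of $V$ with the same character, and they are unitarily equivalent (Specht's criterion).

This shows that the closed subgroup
$$\{(g,B)\in G\times\GL_\nu(\C):\ q(\pi(g)w)=Bq(w)B^*\text{ for all }w\in V\}$$
projects onto $G$. Its Lie algebra then projects onto $\mf g$, and this surjection splits by Levi's theorem. We obtain a homomorphism $\phi\colon\mf g\to\mf{gl}_\nu(\C)$ such that
$$q(Zw)=\phi(Z)q(w)+q(w)\phi(Z)^*,\qquad Z\in\mf g.$$
It is not zero, because $\mf gV=V$ and $q\neq0$. A non-trivial representation of $\mf g_\C=\mf{sp}_{2m+2}(\C)$ has dimension at least $2m+2$.
\end{proof}

\section{Actions of quaternionic lattices: the non-linear case}
\label{sec:nonlinear}

In this section $T$ is assumed not to be linear. For $x\in X$ set $f_x(g)=u(g)(x)$. By Proposition \ref{green}.(2), Lemma \ref{bgg} applies to $f_x$.

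\subsection{The obstruction to linearity is bounded}

\begin{lemma}
\label{bounded}
We have $k=1$. For $D\in\mc D_1$ the distributions $R(D)f_x$ are functions in $L^\infty(G)$, bounded independently of $x$, and they do not vanish for all $D$ and $x$.
\end{lemma}

\begin{proof}
Fix $D\in\mc D_k$ and a smooth probability density $\psi$ with compact support on $\bar N$. Integrating by parts, we have $R(\psi)R(D)=R(\psi_D)$ for some complex valued $\psi_D\in C_c^\infty(\bar N)$. Moreover $\pi(\psi_D)v=\pi(\psi)Dv=0$.

Consequently the integral $\int_{\bar N}\psi_D(y)f_x(gy)\,dy$ does not change if we compute the potential of $T(gy)$ with respect to $\sigma_g$ instead of $\sigma$: the two potentials differ by a linear function of $\pi(y)v$. This gives
$$|R(\psi_D)f_x(g)|\leq F(g):=\int_{\bar N}|\psi_D(y)|\,\norm{T(gy)-\sigma_g(\pi(gy)v)}\,dy.$$
The function $F$ is $\Gamma$-invariant. It belongs to $L^1(\Gamma\backslash G)$ by Proposition \ref{green}.(3) and \eqref{basic estimate}.

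Let $\psi_t$ be the image of $\psi\,dy$ under $y\mapsto a_tya_{-t}$. Applying $R(a_t)$ and Lemma \ref{bgg}.(1), we get
$$|R(\psi_t)R(D)f_x(g)|\leq e^{-(k-1)t}F(ga_t).$$
As $t\to+\infty$ the measures $\psi_t$ concentrate at the identity. By the Howe--Moore theorem, the functions $F(ga_t)$ converge weakly on $G$ to the mean value $\bar F$ of $F$. Hence $R(D)f_x=0$ if $k\geq2$, and $|R(D)f_x|\leq\bar F$ if $k=1$.

If all the $R(D)f_x$ vanished, every $f_x$ would be a matrix coefficient by Lemma \ref{bgg}.(2). Then $\pi(\chi)v=0$ would imply $u(\chi)=0$, and $T$ would be linear.
\end{proof}

\subsection{The potentials have a large image}

We now zoom in at a Lebesgue point of the obstruction, as in the proof of Mostow's rigidity theorem.

\begin{lemma}
\label{large image}
There exist $\chi_1,\ldots,\chi_J\in C_c^\infty(G)$, with $\pi(\chi_i)v=0$, such that the image of
$$\Psi=(u(\chi_1),\ldots,u(\chi_J))\colon X\to\R^J$$
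contains a submanifold of dimension at least $6m-2$.
\end{lemma}

\begin{proof}
Fix an $M$-invariant Euclidean norm on $\mc D_1^*$. Let $\mc B$ be the space of classes of bounded measurable maps $h\colon G\to\mc D_1^*$ such that $h(gba_tn)=b^{-1}h(g)$, with the weak-$*$ topology. The group $G$ acts on $\mc B$ by left translations, and this action is jointly continuous on bounded sets.

\emph{Step 1: an equivariant map $X\to\mc B$.} By Lemmas \ref{bgg}.(1) and \ref{bounded}, the formula $\tilde h_x(g)(D)=R(D)f_x(g)$ defines a bounded family in $\mc B$. It is not constant, since $\tilde h_{x_0}=0$. It depends continuously on $x$, because all the functions $u(\chi)$ are continuous. The relation $T(\gamma g)=\gamma_*T(g)$ shows that
$$g\mapsto f_{\gamma x}(\gamma g)-f_{\gamma x'}(\gamma g)-f_x(g)+f_{x'}(g)$$
is a matrix coefficient. Therefore $\tilde h_{\gamma x}-\gamma\cdot\tilde h_x$ does not depend on $x$.

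Choose a countable $\Gamma$-invariant set $X_0\neq\emptyset$ in $X$, and let $z(g)$ be the centre of the smallest ball containing $\{\tilde h_x(g):x\in X_0\}$. This centre is equivariant under translations and under $M$. Hence $z\in\mc B$, and $h_x:=\tilde h_x-z$ satisfies $h_{\gamma x}=\gamma\cdot h_x$. The set $\Sigma=\{h_x:x\in X\}$ is thus compact, $\Gamma$-invariant and different from $\{0\}$.

\emph{Step 2: $\Sigma$ contains a non-zero $G$-orbit.} Let $h\in\Sigma$ be non-zero. By the Lebesgue differentiation theorem on $\bar N$ \cite{FS82} and Fubini's theorem, for almost every $g$ the functions
$$\bar n\mapsto h(ga_t\bar n)=h(g\,a_t\bar na_{-t})$$
converge in $L^1_{loc}(\bar N)$ to the constant $h(g)$ as $t\to+\infty$. Choose such a $g$ for which $z_0:=h(g)\neq0$ and whose forward $A$-orbit is dense in $\Gamma\backslash G$. Then $(ga_t)^{-1}\cdot h$ converges to the element $h^0\in\mc B$ defined on the open Bruhat cell by
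$$h^0(\bar nba_tn)=b^{-1}z_0.$$
Given $y\in G$, there are $\gamma_j\in\Gamma$ and $t_j\to+\infty$ with $\gamma_jga_{t_j}\to y$. Then $\gamma_j\cdot h\to y\cdot h^0$. Hence $G\cdot h^0\subset\Sigma$.

\emph{Step 3: the dimension of the orbit.} The stabilizer of $h^0$ contains $A\bar N$. If it were not contained in $MA\bar N$, it would contain $N$ by the Bruhat decomposition, and so it would equal $G$. Then $z_0$ would be fixed by $M$, contradicting Lemma \ref{M-orbits}. So the stabilizer is $M_{z_0}A\bar N$, and by the same lemma its codimension is
$$\dim N+\dim(M\cdot z_0)\geq(4m-1)+(2m-1)=6m-2.$$

The functionals $h\mapsto\mathrm{Re}\int\chi(g)h(g)(D)\,dg$, with $\chi\in C_c^\infty(G)$ and $D\in\mc D_1$, restrict to smooth functions on the orbit. If an element of $\mf g$ is killed by all their differentials at $h^0$, then it kills the distribution $h^0$ and is tangent to the stabilizer. So finitely many of these functionals define an immersion of the orbit near $h^0$. Finally, the value of such a functional at $h_x$ is $u(\chi')(x)$ plus a constant, where $\chi'$ is the real part of the image of $\chi$ under the transpose of $R(D)$. We have $\pi(\chi')v=0$ because $Dv=0$.
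\end{proof}

\subsection{A modulus of continuity}

When $\Gamma$ is cocompact the potentials are H\"older continuous. In general the following weaker estimate is enough.

\begin{lemma}
\label{modulus}
For $\chi\in C_c^\infty(G)$ and for nearby points $x,x'\in X$,
$$|u(\chi)(x)-u(\chi)(x')|\lesssim|\log\dist(x,x')|^{-5}.$$
\end{lemma}

\begin{proof}
We have $\lambda=2$ and $9<4m+2$. Hence $\tau\in L^9(\Gamma\backslash G)$ and $E\in L^3(\Gamma\backslash G)$, and $\norm{u}_\infty$ is in $L^3$ on the support $\Omega$ of $\chi$. Given a large number $\Lambda$, set $t=\lceil3\log\Lambda\rceil$ and write $u(g)=u_t(g)+u_t'(g)$, where $u_t(g)$ is the potential of $(\sigma_{ga_t}-\sigma)(\pi(g)v)$ vanishing at $x_0$. By Proposition \ref{green}.(2), $\norm{u_t'(g)}_\infty\leq e^{-2t}E(ga_t)$, so
$$\int_\Omega\norm{u_t'(g)}_\infty\,dg\lesssim\Lambda^{-6}.$$

Fix a finite generating set of $\Gamma$, and let $\Omega'\subset\Omega$ be the set where $\gamma(ga_t)$ has word length greater than $\Lambda$. By Lemma \ref{cusps}.(2) this length is $\lesssim\sum_{j=0}^t\tau(ga_j)$, a function whose norm in $L^9(\Omega)$ is $\lesssim t$. Thus $\Omega'$ has measure $\lesssim(t/\Lambda)^9$, and H\"older's inequality gives
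$$\int_{\Omega'}\norm{u(g)}_\infty\,dg\lesssim(t/\Lambda)^6\lesssim\Lambda^{-5}.$$

For $g\in\Omega\setminus\Omega'$, telescope along a word of length at most $\Lambda$. Each generator has bounded Lipschitz constant on $X$ and bounded norm on $W$, so $u_t(g)$ is $e^{C\Lambda}$-Lipschitz for some constant $C$. Altogether,
$$|u(\chi)(x)-u(\chi)(x')|\lesssim e^{C\Lambda}\dist(x,x')+\Lambda^{-5},$$
and we take $\Lambda=|\log\dist(x,x')|/(2C)$.
\end{proof}

\subsection{Counting Monge--Amp\`ere masses}

The next lemma does not involve the group. It rests on the principle behind Demailly's bounds for Seshadri constants \cite{Dem92}: each logarithmic pole uses up a definite part of the volume of the class.

\begin{lemma}
\label{counting}
Let $S\in\mc Z$ be a positive current such that $[S]^j\kappa^{d-j}=0$ for $j>\nu$. Let $\Psi\colon X\to\R^J$ be a map whose components satisfy $-S\leq dd^c\Psi_i\leq S$ and have the modulus of continuity of Lemma \ref{modulus}. Then an $\varepsilon$-separated subset of $\Psi(X)$ has $O(\varepsilon^{-11\nu/5})$ elements as $\varepsilon\to0$.
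\end{lemma}

\begin{proof}
Let $p_j=\Psi(x_j)$, $j\in I$, be $\varepsilon$-separated, and set
$$\ell_j=2\,p_j\cdot\Psi-|p_j|^2=|\Psi|^2-|\Psi-p_j|^2.$$
Since $\Psi$ is bounded, $dd^c\ell_j\geq-C_1S$ with $C_1$ independent of $j$ and $\varepsilon$.

Using a fixed finite atlas, choose coordinates $z_j$ centred at $x_j$. There is a radius $r$ with $|\log r|\asymp\varepsilon^{-1/5}$ such that $|\Psi-p_j|\leq\varepsilon/4$ on the ball $B_j=\{|z_j|<r\}$. These balls are disjoint, and
\begin{equation}
\label{peak}
\ell_j\geq\ell_i+\varepsilon^2/2\quad\text{on }B_j,\qquad\text{for all }i\neq j.
\end{equation}

Let $\theta$ be a fixed cut-off function, equal to $1$ near the origin and supported in a small ball. Set
$$\varphi_j=\max\big(\theta(z_j)\log|z_j|,\ 2\log r\big),$$
extended by $0$ to $X$. Then $2\log r\leq\varphi_j\leq0$, and $dd^c\varphi_j\geq-C_2\omega$ with a uniform constant $C_2$. On $B_j$ the function $\varphi_j$ is plurisubharmonic, and $\int_{B_j}(dd^c\varphi_j)^d=1$. Now put
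$$\delta=\frac{\varepsilon^2}{8|\log r|}\asymp\varepsilon^{11/5},\qquad\Theta=C_1S+C_2\delta\omega+dd^c\max_{j\in I}(\ell_j+\delta\varphi_j).$$
The current $\Theta$ is positive and has continuous local potentials. By \eqref{peak}, the maximum on $B_j$ is attained by the $j$-th function, so $\Theta-\delta\,dd^c\varphi_j$ is a positive closed current on $B_j$. Hence $\int_{B_j}\Theta^d\geq\delta^d$, and
$$|I|\,\delta^d\leq\int_X\Theta^d=(C_1[S]+C_2\delta\kappa)^d\lesssim\delta^{d-\nu}.$$
This is the required bound.
\end{proof}

\begin{prop}
\label{prop:nonlinear}
If $T$ is not linear, then $k=1$ and $11\nu\geq5(6m-2)$.
\end{prop}

\begin{proof}
We know that $k=1$. Let $\Psi$ be as in Lemma \ref{large image}, so that $dd^c\Psi_i=T(\chi_i)$. Choose $\chi_0\in C_c^\infty(G)$ with $\chi_0\geq|\chi_i|$ for all $i$, and let $S=T(\chi_0)$. The class of $S$ lies in $V$, and $-S\leq dd^c\Psi_i\leq S$ because the $T(g)$ are positive. So Lemmas \ref{modulus} and \ref{counting} apply. On the other hand $\Psi(X)$ contains a submanifold of dimension $6m-2$, hence $\varepsilon$-separated sets with $\gtrsim\varepsilon^{-(6m-2)}$ elements.
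\end{proof}

\subsection{The case $m=2$}

For $m=2$, Proposition \ref{prop:nonlinear} does not rule out manifolds of dimension $5$. They are excluded by the Hodge index theorem.

\begin{prop}
\label{prop:quintic}
The case $m=2$, $k=1$, $\nu=d=5$ does not occur.
\end{prop}

\begin{proof}
View $G$ as the group of a Hermitian form of signature $(1,2)$ on $\Hq^3$. Then $V_1$ is the space of self-adjoint endomorphisms of $\Hq^3$ with real trace zero. We can identify it with $V$ so that $\pi(G)v$ is the set of endomorphisms $\xi\xi^*$, with $\xi\neq0$ isotropic. The algebra of invariant polynomials is generated by $\tr w^2$ and $\tr w^3$. By Lemma \ref{invariant polynomial}, the quintic $P$ is therefore a non-zero multiple of $\tr w^2\cdot\tr w^3$.

Let $\Delta$ be the $3\times3$ matrix with $0$ on the diagonal and $1$ elsewhere. It has signature $(1,2)$, so it is the Gram matrix of a basis $\xi_1,\xi_2,\xi_3$ of isotropic vectors. The classes $v_i=\xi_i\xi_i^*$ are nef. A real symmetric matrix $x$ with $\sum_{i\neq j}x_{ij}=0$ defines an element $\sum x_{ij}\xi_i\xi_j^*$ of $V$, whose matrix in this basis is $x\Delta$. Since $\tr\big((x\Delta)^3\big)=3\det(x\Delta)=6\det x$, on these elements
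$$P=C\,\det x\cdot\tr\big((x\Delta)^2\big),\qquad C\neq0.$$
Evaluating at the nef class $v_1+v_2+v_3$ gives $C>0$.

Below, $\{i,j,l\}=\{1,2,3\}$. For $y\in\R^3$ with $y_1+y_2+y_3=0$, let $x(y)$ be the matrix with entries $x_{ii}=y_i$ and $x_{jl}=2y_i$, and let $w_y\in V$ be the corresponding class. For $x=\mathrm{diag}(s_1,s_2,s_3)+x(y)$ one computes
\begin{align*}
\det x&=s_1s_2s_3+\sum_iy_is_js_l+\sum_i(y_jy_l-4y_i^2)s_i+\det x(y),\\
\tr\big((x\Delta)^2\big)&=2\sum_is_js_l+6\sum_iy_is_i+7|y|^2.
\end{align*}
The coefficient of $s_1s_2s_3$ in the product is $7|y|^2+6|y|^2-9|y|^2=4|y|^2$. Hence the intersection numbers satisfy
$$60\,v_1v_2v_3w_y^2=4C|y|^2.$$
The form $w\mapsto v_1v_2v_3w^2$ is thus positive definite on a plane, which contradicts Theorem \ref{hodge}.
\end{proof}

\section{Actions of quaternionic lattices: proof of Theorems \ref{thm:zimmer} and \ref{thm:cohomology}}
\label{sec:proofs}

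\subsection{Proof of Theorem \ref{thm:cohomology}}

Suppose that the action on cohomology has infinite image and that $d\leq2m+1$. Then Section \ref{sec:green} applies, and $\nu\leq2m+1$. By Proposition \ref{prop:linear} the family $T$ is not linear. Proposition \ref{prop:nonlinear} gives $k=1$ and
$$30m-10\leq11\nu\leq22m+11.$$
This forces $m=2$ and $\nu=d=5$, which contradicts Proposition \ref{prop:quintic}. \qed

\subsection{Proof of Theorem \ref{thm:zimmer}}
\label{sec:proof A}

The reduction to a connected group follows \cite{Can04,CZ12}. Suppose that $d\leq2m+1$; we pass freely to finite index subgroups. By Theorem \ref{thm:cohomology} and \cite{Fuj78,Lie78}, we may assume that $\Gamma$ maps to $\Aut(X)^0$. By the same references, this group is an extension of a complex torus by a linear algebraic group. Since $\Gamma$ has finite abelianization, we may assume that its image lies in the linear part and has connected Zariski closure.

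This closure is non-trivial and has no non-trivial abelian quotient, so it has a simple adjoint quotient $\mathbf S$. The image of $\Gamma$ in $\mathbf S$ is finitely generated and Zariski dense, so some element has an eigenvalue which is not a root of unity. By \cite[Lemma 4.1]{Tit72}, the image becomes unbounded after a finitely generated field of definition is embedded in a suitable local field. By Theorem \ref{superrigidity}.(2), $\mathbf S$ has type $C_{m+1}$. The Levi decomposition then provides a non-trivial holomorphic action of $\Sp_{2m+2}(\C)$ on $X$.

This group acts trivially on the Albanese torus, so a Borel subgroup fixes a point $x\in X$ by Sommese's theorem \cite{Som73}. If the whole group fixed $x$, its action on $T_xX$ would be trivial, because $d<2m+2$. Its compact form would then act trivially on $X$ by linearization, and so would the group itself. Hence the orbit of $x$ is a flag variety of positive dimension. As $m\geq2$, such a variety has dimension at least $2m+1$, with equality only for $\Pj^{2m+1}(\C)$. Thus $d=2m+1$, and the orbit, being open and closed, is all of $X$. \qed

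\subsection{Examples on projective spaces and tori}

\begin{ex}
The inclusion $G\subset\Sp_{2m+2}(\C)$ gives an action of every lattice on $\Pj^{2m+1}(\C)$, with kernel of order at most $2$. The answer to Question \ref{main question} is therefore exactly $2m+1$.
\end{ex}

\begin{ex}
Let $\mc O=\Z+\Z i+\Z j+\Z ij\subset\Hq$, and let $\Gamma=G\cap\GL_{m+1}(\mc O)$, where $G$ is defined by the standard diagonal form. This is a lattice by the theorem of Borel and Harish-Chandra. It acts on the left on the torus $X=\Hq^{m+1}/\mc O^{m+1}$, and preserves the complex structure given by right multiplication by $i$. The complex dimension of $X$ is $2m+2$ and $\Gamma$ acts faithfully on $H^1(X,\Z)$. So the bound of Theorem \ref{thm:cohomology} cannot be improved.
\end{ex}

\subsection{The octonionic case}

The only other simple Lie group of rank one with property (T) is $F_4^{-20}$. For this group $\dim N=15$ and $M=\mathrm{Spin}(7)$, whose non-trivial orbits have dimension at least $6$. The argument of Lemma \ref{large image} then only guarantees an image of dimension $21$. This is too small to reach the expected bounds, which are the dimensions of the smallest flag variety and of the smallest representation. We leave this case open.

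\begin{que}
Do Theorems \ref{thm:zimmer} and \ref{thm:cohomology} hold for the lattices of $F_4^{-20}$, with the lower bounds $15$ and $26$ respectively?
\end{que}

\end{document}
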